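# Lozenge tiling dynamics: Gaussian fluctuations around the hydrodynamic equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the long-jump dynamics of lozenge tilings of the $L\times L$ torus, started far from equilibrium. Laslier and Toninelli proved that the height function, divided by $L$, follows a non-linear parabolic PDE. We prove the corresponding central limit theorem. For a smooth initial profile without frozen regions, the difference between the height function and its hydrodynamic approximation converges, with no normalization and no further centering, to the solution of the linearized PDE driven by white noise. The variance of the noise is twice the mobility. The main tool is a second-order equivalence of ensembles for tilings with arbitrary almost planar boundary conditions.

## 1. Introduction

The macroscopic theory of an interface between two coexisting phases [Sp] makes two predictions. The first is that, on diffusive scales, the height solves
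$$\partial_t\psi=\mu(\nabla\psi)\sum_{i,j}\sigma_{ij}(\nabla\psi)\,\partial_i\partial_j\psi ,$$
where $\sigma$ is the surface tension and $\mu$ the mobility. The second is that the deviations from $\psi$ solve the linearization of this equation, forced by a white noise of variance $2\mu(\nabla\psi)$.

For the lozenge tiling dynamics of Luby, Randall and Sinclair [LRS], the PDE was identified in [LT2] and the first prediction was proved in [LT3]. That paper leaves the space-time fluctuations around the PDE as an open problem. Here we solve this problem for smooth initial profiles. The theorem of [LT3] determines the height up to $o(L)$. Ours determines its macroscopic averages, in law, up to $o(1)$.

Out of equilibrium, fluctuation theorems for non-linear conservative systems are scarce. The classical ones are one-dimensional [FPV, CY]. In dimension $d\le3$, Jara and Menezes [JM] treated weakly asymmetric exclusion, and Landim and Sethuraman [LS] recently treated gradient exclusion processes. These results do not cover tilings, whose Gibbs measures have long-range constraints and power-law correlations. Recent work on tiling dynamics, such as [AT], concerns mixing times.

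The difficulty is to replace the microscopic current by a function of the slope with error $o(1/L)$. Convergence of local statistics for general boundary conditions is a theorem of Aggarwal [A], but we need a much smaller error. We show that in a box of size $\ell$, with any boundary condition within $M$ of a plane, the averaged current is determined by the averaged slope up to essentially $M^C\ell^{-2}$ (Theorem 4.2). We also need to know that the evolving interface is almost planar on mesoscopic scales. We obtain this by adding a confining force and proving afterwards that it displaces a negligible volume.

Several ingredients are borrowed. The deduction of a Boltzmann–Gibbs principle from a small relative entropy production follows Chang and Yau [CY], and the Feynman–Kac bound with a time-dependent reference measure follows [JM]. The contour integrals of Section 4 are local versions of Nekrasov's discrete loop equations [BGG], used with high moments as in [BMP]. Hexagons serve as local barriers as in [LT1].

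**Organization of the article.** Section 2 states the result and Section 3 collects preliminaries. Section 4 concerns Gibbs measures, and Section 5 extends its conclusions to measures with small entropy production. Section 6 studies the confined dynamics. The proof is concluded in Section 7.

## 2. Model and results

### 2.1. Height functions

Let $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$ and $\partial_i=e_i\cdot\nabla$. A *height function* is a map $h:\mathbb Z^2\to\mathbb Z$ such that
$$n_i(x):=h(x+e_i)-h(x)+\mathbf 1_{i=3}\in\{0,1\},\qquad i=1,2,3.$$
The $n_i$ are the indicators of the three types of lozenges, and the three directions play symmetric roles.

Let $\mathbb T$ be the open triangle of slopes $\rho=(\rho_1,\rho_2)$ for which $\rho_1$, $\rho_2$ and $\rho_3:=1-\rho_1-\rho_2$ are positive. If $\nabla u\in\mathbb T$ everywhere, then $\lfloor u\rfloor$ is a height function.

Fix slopes $\bar\rho^{(L)}\in L^{-1}\mathbb Z^2$ converging to $\bar\rho\in\mathbb T$. The state space consists of the height functions for which $h(x)-\bar\rho^{(L)}\cdot x$ is $L$-periodic. Sums and integrals of periodic functions are taken over one period, and $\langle\phi,h\rangle=\sum_x\phi(x)h(x)$.

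### 2.2. The dynamics

If $h(x\pm e_1)=h(x\pm e_2)=h(x)\pm1$, with the same sign throughout, there is an upward ($+$) or downward ($-$) *move with tip $x$*. Its *tower* is
$$I=\{x\pm je_3:\ j\ge0,\ h(x\pm je_3)=h(x)\mp j\},\qquad k=|I| .$$
The move replaces $h$ by $h\pm\mathbf 1_I$, at rate $1/(2k)$. The generator $\mathcal L$ is symmetric. This is the dynamics of [LT3], before time is accelerated by $L^2$.

### 2.3. Fluctuations around the hydrodynamic limit

Set
$$\mu(\rho)=\frac{\sin\pi\rho_1\,\sin\pi\rho_2}{2\pi\sin\pi\rho_3},\qquad \sigma(\rho)=\frac1\pi\sum_{i=1}^3\int_0^{\pi\rho_i}\log(2\sin u)\,du .$$
We write $\mu'$ for the gradient of $\mu$, $\sigma_{ij}$ for the Hessian of $\sigma$, and $\Delta_\rho=\sum_{i,j\le2}\sigma_{ij}(\rho)\partial_i\partial_j$. The matrix $(\sigma_{ij})$ is positive definite with determinant $\pi^2$. The hydrodynamic equation is
$$\partial_t\psi=\mu(\rho)\Delta_\rho\psi=(\partial_1+\partial_2)\mu(\rho)-\tfrac12\partial_1\partial_2\psi,\qquad\rho=\bar\rho+\nabla\psi .\tag{2.1}$$

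Let $\psi_0$ be a $C^\infty$ function on the unit torus with $\bar\rho+\nabla\psi_0\in\mathbb T$ everywhere. Then (2.1) has a unique global smooth solution $\psi$, and $\rho$ stays in a compact subset of $\mathbb T$ [LT3, Section 3]. Let $\psi^L$ be the solution with $\bar\rho^{(L)}$ in place of $\bar\rho$. It converges smoothly to $\psi$. Define
$$\Psi_t(x)=\bar\rho^{(L)}\cdot x+L\,\psi^L(t/L^2,x/L).$$

**Assumption 2.1.** The initial configuration satisfies $\max_x|h_0(x)-\Psi_0(x)|\le L^a$.

The fluctuation field is
$$\xi^L_t(\varphi)=\frac1{L^2}\sum_x\varphi(x/L)\,\big(h_{L^2t}(x)-\Psi_{L^2t}(x)\big).$$
The linearization of (2.1) is the uniformly elliptic, divergence form operator
$$\mathcal G_tu=(\partial_1+\partial_2)\big(\mu'(\bar\rho+\nabla\psi_t)\cdot\nabla u\big)-\tfrac12\partial_1\partial_2u .$$
For $s\le t$, let $S_{s,t}\varphi$ solve $(\partial_s+\mathcal G_s^*)S_{s,t}\varphi=0$ with $S_{t,t}\varphi=\varphi$. Define $S^L_{s,t}$ in the same way from $\bar\rho^{(L)}$ and $\psi^L$.

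**Theorem 2.2.** There is an absolute constant $a_0>0$ such that the following holds under Assumption 2.1, for every $0<a\le a_0$ and $T>0$.

(i) For $L$ large,
$$\sup_{t\le TL^2}\frac1{L^2}\,\mathbb E\sum_x|h_t(x)-\Psi_t(x)|\le4L^{\sqrt a}.$$

(ii) For $t_1,\dots,t_n\le T$ and smooth $\varphi_1,\dots,\varphi_n$, the vector
$$\big(\xi^L_{t_i}(\varphi_i)-\xi^L_0(S^L_{0,t_i}\varphi_i)\big)_{i\le n}$$
converges in law to a centered Gaussian vector with covariance
$$2\int_0^{t_i\wedge t_j}\!\!\int\mu(\bar\rho+\nabla\psi_s)\,S_{s,t_i}\varphi_i\;S_{s,t_j}\varphi_j\;du\,ds .$$

For $h_0=\lfloor\Psi_0\rfloor$, part (i) gives an error $L^{o(1)}$. This exponent is optimal, by (ii).

Since the sequence of initial configurations is arbitrary, we may condition on a random one. This gives the following consequence.

**Corollary 2.3.** Suppose that Assumption 2.1 holds with $a=a_0$ and probability tending to one, and that $\xi_0^L$ converges in law to $\xi_0$ in some Sobolev space $H^{-m}$. Then the finite-dimensional distributions of $\xi^L$ converge to those of the solution of
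$$\partial_t\xi=\mathcal G_t\xi+\sqrt{2\mu(\bar\rho+\nabla\psi_t)}\;\dot{\mathcal W},$$
where $\dot{\mathcal W}$ is a space-time white noise independent of $\xi_0$.

We do not treat frozen regions, non-periodic boundary conditions or the single-flip dynamics.

### 2.4. Short sketch of the proof

The drift of $h$ is a linear term plus the derivative of a single non-linear observable, the current $J$. To compute the mean of $J$ in a box, we cut the box along a lattice line. By monotonicity, flipping one site of that line changes the partition function of each half almost as it would change a Vandermonde determinant. A suitable combination of the two halves cancels the first-order error, and a contour integral evaluates the main term.

A multiscale decomposition then bounds the error in the current, under any almost planar measure, by the entropy production of that measure. For the confined dynamics, the entropy production is bounded in terms of the number of forced jumps. An energy estimate bounds the number of forced jumps by the error in the current. These three bounds close.

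## 3. Preliminaries

We fix a small absolute constant $\gamma>0$, take $a_0$ much smaller than $\gamma^2$, and set
$$\kappa=L^a,\qquad K=L^{\sqrt a}.$$
Constants $C$ in exponents are absolute, so that $\kappa^C\ll K$ and $K^C\ll L^\gamma$. Other constants may depend on $a$, $T$, $\psi$ and the test functions. All slopes lie in a compact set $\mathcal A\subset\mathbb T$, which we enlarge when necessary. We ignore the rounding of lengths to integers.

A quantity is *negligible* if it is $O(L^{-D})$ for every $D$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ if, for every $\epsilon>0$, $|X|\le L^\epsilon Y$ w.o.p.

Let $g_s$ be the centered Gaussian density on $\mathbb R^2$ with covariance $s^2\,\mathrm{Id}$. Suppose that $s$ is at least a positive power of $L$. Then cutting $g_s$ off at distance $s\log L$, or replacing its lattice sums against slowly varying smooth functions by integrals, causes negligible errors. We do both without comment. We write $\phi(I)=\sum_{x\in I}\phi(x)$.

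If $h$ is within $M$ of a function with gradient in $\mathcal A$, then all its towers have length $O(M)$.

### 3.1. The current and the monotone coupling

Define a positive measure $J$, depending on $h$, by
$$J(\phi)=\sum_{\rm moves}\frac1{2k}\sum_{j=0}^{k-1}\int_{-1/2}^{j}\phi(x\pm ue_3)\,du .$$
Each move has mass $k/4$. An upward move with tip $x$ and its reverse together contribute
$$\frac12\int_{-1/2}^{k-1/2}\phi(x+ue_3)\,du .\tag{3.1}$$

**Lemma 3.1.** With $\nabla_i$ the forward differences,
$$\mathcal L\langle\phi,h\rangle=J(\partial_3\phi)-\frac12\sum_x\phi(x-e_3/2)\,\nabla_1\nabla_2h(x).$$

*Proof.* A move contributes $\pm\phi(I)/(2k)$ to the left side. This equals $\pm\frac12\phi(x\mp e_3/2)$ plus its contribution to $J(\partial_3\phi)$. Moreover $\nabla_1\nabla_2h(x)$ equals $-1$ if $x$ is the tip of an upward move, $+1$ if $x-e_3$ is the tip of a downward move, and $0$ otherwise. ∎

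Taking $\phi=1$ shows that upward and downward moves are equally numerous, and that $\sum_xh_t(x)$ is a martingale.

We recall the coupling of [LRS]. Give each tip and each sign a clock of rate $1/2$ with uniform marks $U\in[0,1]$, and perform the move if it exists and $U\le1/k$. Let $h\le h'$ and consider an upward move of $h$ with tip $x$. If $h(x)<h'(x)$, it cannot break the order. If $h(x)=h'(x)$, then $h'$ also has this move, with a tower that is no longer. Downward moves are symmetric, so the order is preserved. Comparing with $h\wedge h'$ and $h\vee h'$ gives, for any two configurations,
$$\|h_t-h'_t\|_1\ \text{ is a supermartingale.}\tag{3.2}$$

### 3.2. Gibbs measures

For a finite set $B$, a boundary condition $\zeta$ and a field $\lambda:B\to\mathbb R$, the Gibbs measure $\pi_B^{\zeta,\lambda}$ gives weight $e^{\langle\lambda,h\rangle}$ to each extension $h$ of $\zeta$. It is stochastically increasing in $\zeta$ and in $\lambda$. We use two known results.

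**(F1)** [CKP, KOS, Sh] For $\rho\in\mathbb T$, the uniform measures on tori with slopes tending to $\rho$ converge locally to a translation invariant Gibbs measure $\pi_\rho$, whose entropy per site is $-\sigma(\rho)$. Along a lattice line of direction $e_i$, the $n_i$ form a discrete sine process. Their partial sums are therefore sums of independent Bernoulli variables with logarithmic variance. In particular, $h(x)-h(0)-\rho\cdot x\prec1$ for $|x|\le L$.

**(F2)** Let $\rho\in\mathcal A$, choose a sign, and let $R$ be large. There are a quadratic form $q$, with uniformly bounded coefficients and $q(0,1)=\pm1$, and a hexagon whose uniform tiling satisfies
$$\max_{|x|\le R^{2/3}}|h(x)-\rho\cdot x-q(x)/R|\le R^\epsilon$$
with probability $1-O(R^{-D})$, for all $\epsilon,D>0$.

The second statement combines two results. Hexagons realize the second-order Taylor expansions of smooth limit shapes [LT1, Theorem 2 and Section 4]. The height function of a hexagon is within $R^\epsilon$ of its limit shape, uniformly on compact subsets of the liquid region ([P] and [LT1, Section 3.2]).

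Let $B_\ell=\{x\in\mathbb Z^2:|x|_\infty<\ell\}$.

**Lemma 3.2.** Let $\lambda$ be constant with $|\lambda|\ell\le1$. For any $\zeta$, the measure $\pi=\pi^{\zeta,\lambda}_{B_\ell}$ satisfies
$$\operatorname{Var}_\pi F\le C\ell^2\sum_h\pi(h)\sum_{\text{moves in }B_\ell}\frac1k\big(F(h\pm\mathbf 1_I)-F(h)\big)^2 .$$

*Proof.* We use Wilson's argument [W] with an exponential metric as in [GPR]. Call the edges with $n_3=1$ particles. They interlace on the lines $d=x_1-x_2=\text{const}$, and we measure positions along these lines by $p=(x_1+x_2)/2$. Let $q=e^\lambda$. By continuity we may assume $q\ne1$.

Resample each particle at rate one from its conditional law. This law is proportional to $q^X$ on an interval $\{X_-,\dots,X_+\}$, and
$$\mathbf E\,q^X=\frac{q^{X_-}+q^{X_++1}}{1+q}.\tag{3.3}$$
Use the $\ell^1$ distance with weights $q^{p}\omega(d)$, where $\omega(d)=\cos(\pi d/4\ell)$. Couple $h$ and $h+\mathbf 1_x$ monotonically.

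Resampling the particle at which they differ reduces the distance by $q^p\omega(d)$. On each neighbouring line, at most one interval differs between the two configurations. Either some $X_-$ changes from $p$ to $p+1$, or some $X_+$ changes from $p-1$ to $p$. These alternatives exclude each other, because they require the corresponding particle two lines away to lie on opposite sides of $p$. By (3.3), the expected increase of the distance is in both cases
$$\frac{q^{p+1/2}}{1+q}\,\omega(d\pm1)\le\tfrac12\,q^p\,\omega(d\pm1).$$
Path coupling gives a spectral gap of at least $1-\cos(\pi/4\ell)$. Finally, a jump of length $k$ has rate at most $C/k$ in this chain. ∎

## 4. Gibbs measures with almost planar boundary conditions

**Definition 4.1.** Let $L^c\le M\le\ell^{1/10}$ and $\ell\le L$, for a fixed $c>0$. Let $Q$ be a polynomial of degree at most two, with $\nabla Q(0)\in\mathcal A$ and $|D^2Q|\le C/L$. If $Q$ is not affine, assume also that $\ell\le L^{1/2+\gamma}$ and $M\le L^\gamma$. We call $\pi^{\zeta,\lambda}_{B_\ell}$ *admissible* if
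$$|\zeta-Q|\le M\ \text{ on }\partial B_\ell,\qquad|\lambda+\Delta_{\nabla Q(0)}Q|\le M\ell^{-2}\ \text{ in }B_\ell .$$

Constant factors in these conditions are immaterial. We write $\mathbf P,\mathbf E$ for this measure and $w=h-Q$.

**Theorem 4.2.** For an admissible measure the following hold.

(a) W.o.p. $|w|\le CM$ in $B_\ell$.

(b) $w(x)-w(x')\prec1+M|x-x'|/\ell$ for $x,x'\in B_{\ell/2}$.

(c) If $M^2\le s\le\ell/\log^2L$, $|x_0|\le2$ and $g=g_s(\cdot-x_0)$, then
$$\mathbf E\Big[J(g)-\int g\,\mu(\nabla Q)+\big\langle\operatorname{div}\big(g\,\mu'(\nabla Q)\big),w\big\rangle\Big]=O(M^Cs^{-2}).$$

Sections 4.1–4.3 prove the theorem when $Q$ is affine or $\ell\le\sqrt L$. Section 4.4 uses the affine case to treat the remaining one. Throughout this section we write $x=(t,y)$ and call $h(t,\cdot)$ a *column*. We set
$$\beta(\rho)=\frac{\sin\pi\rho_1}{\sin\pi\rho_3}=\exp\big(\partial_{\rho_1}\sigma(\rho)\big).$$

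### 4.1. An exactly solvable chain

Consider height functions with $h(t,y+N)=h(t,y)+n$, where $n/N$ is bounded away from $0$ and $1$. For a column $\eta$, put $|\eta|=\sum_{y=1}^N\eta(y)$ and
$$\mathsf V(\eta)=\prod_{i<j}\big|\sin(\pi(y_i-y_j)/N)\big| ,$$
where the $y_i$ are the positions of the $n$ rising steps in a period. The same product over the $p=N-n$ flat steps differs from $\mathsf V$ by a constant factor.

From one column to the next, each flat step stays in place or moves one unit to the right. Writing $\mathsf V$ as a determinant in the positions of the flat steps gives
$$\sum_{\eta'}b^{|\eta'|-|\eta|}\,\mathsf V(\eta')=\Lambda(b)\,\mathsf V(\eta),\qquad\Lambda(b)=\prod_{j=-(p-1)/2}^{(p-1)/2}\big(1+be^{2\pi ij/N}\big),\tag{4.1}$$
where $\eta'$ ranges over the possible next columns. The *chain with parameters $(b_t)$* is the usual system of non-colliding Bernoulli walks. Its transition probabilities are
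$$\frac{b_t^{|\eta'|-|\eta|}\,\mathsf V(\eta')}{\Lambda(b_t)\,\mathsf V(\eta)} .$$

More generally, fix column $t_0$ and give the columns $t_0<t\le t_1$ the weight
$$b^{|h(t_1,\cdot)|}\,\mathsf V(h(t_1,\cdot))\,e^{\langle\lambda,h\rangle}.\tag{4.2}$$
This is a Gibbs measure with field $\lambda$ between the end columns. If $\lambda$ depends only on $t$ after some column, then from that column on it is the chain with $b_t=b\exp\sum_{t<t'\le t_1}\lambda(t')$. Since $\log\sin$ is concave, the weight is log-supermodular. Hence the measure is increasing in $b$, in $\lambda$ and in the first column.

**Lemma 4.3.** Let the $\log b_t$ be bounded, and define $\vartheta_t$ by $\beta(\vartheta_t,n/N)=b_t$. For $t\le N\log^3L$ and any initial column,
$$\frac{|h(t,\cdot)|-|h(0,\cdot)|}N-\sum_{t'<t}\vartheta_{t'}\prec1 .$$
If moreover $h(0,y)=ny/N+O(1)$, then $h(t,y)-ny/N-\sum_{t'<t}\vartheta_{t'}\prec1$.

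*Proof.* By (4.1), the increments of $|h(t,\cdot)|$ are independent, with generating functions $\Lambda(b_t\,\cdot)/\Lambda(b_t)$. They are bounded by $N$ and have variance $O(N)$. Their means are
$$\frac N\pi\arg\big(1+b_te^{i\pi p/N}\big)+O(1)=N\vartheta_t+O(1).$$
Bernstein's inequality gives the first claim.

The law proportional to $\mathsf V^2$ is stationary for the steps. It is determinantal with the Dirichlet projection kernel, so under this law each column is within $\prec1$ of an affine function. The second claim follows for a stationary start, and then in general by monotonicity. ∎

For affine $Q$, we obtain (a) by comparing with chains of circumference $4\ell$ and constant fields $\pm M\ell^{-2}$.

### 4.2. Partition functions of half-boxes

Let $\eta$ be a possible value of column $0$ in $B_\ell$, interpolated linearly. Let $A_\pm(\eta)$ be the partition function of the half-box $\pm t>0$, including half of the field on column $0$. Thus $\mathbf P(\eta)=A_+(\eta)A_-(\eta)/Z$.

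Call $y$ a *valley* if $\eta^y:=\eta+\mathbf 1_y$ is a column, and a *peak* if $\eta-\mathbf 1_y$ is. Put $\varrho(y)=\partial_2Q(0,y)$, $\beta(y)=\beta(\nabla Q(0,y))$ and
$$H_y=\int_{|u|<\ell,\ |u-y|>1}\frac{d\eta(u)}{u-y}-\text{p.v.}\int_{-\ell}^\ell\frac{\varrho(u)\,du}{u-y}.$$
A flip at $y$ does not change $H_y$.

**Proposition 4.4.** If $|\eta-Q(0,\cdot)|\le CM$ and $y$ is a valley with $|y|\le\ell/4$, then
$$A_\pm(\eta^y)=A_\pm(\eta)\,\beta(y)^{\pm1}e^{H_y}\big(1+O(M/\ell)\big).$$

*Proof for affine $Q$.* Enlarging $M$, assume that $|\eta-Q|\le M$. The symmetry $h(x)\mapsto-h(-x)$ reduces the claim for $A_-$ to the claim for $A_+$. We prove the upper bound. The lower bound follows by reversing all inequalities and exchanging $\eta$ with $\eta^y$.

Let $c_N(u)=\frac\pi N\cot\frac{\pi u}N$. A *barrier* consists of a chain of circumference $N\ge4\ell$, with $b_t=b_0e^{-\lambda^+t}$ and $\lambda^+\ge\sup\lambda$, and a function $U$ with $U(y+N)=U(y)+n$, such that:

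- **(B1)** $|\partial^j(U-Q(0,\cdot))|\le CM\ell^{-j}$ on $[-\ell,\ell]$ for $j\le2$, and $U\le Q(0,\cdot)-M$ on $[-\ell/2,\ell/2]$.
- **(B2)** The chain started from $\lfloor U\rfloor$ is w.o.p. at least $Q+M$ on the sides $t=\ell$ and $y=\pm\ell$ of $[0,\ell]\times[-\ell,\ell]$.
- **(B3)** For $|y|\le\ell/4$, with the integral taken over a period,
$$\log b_0+\text{p.v.}\int c_N(u-y)\,dU(u)=\log\beta(y)+O(M/\ell).$$

*Step 1: a barrier gives the upper bound, for any $Q$.* Let $\tilde\eta$ equal $\eta\vee\lfloor U\rfloor$ on $[-\ell,\ell]$ and $\lfloor U\rfloor$ on the rest of the period. Then $\tilde\eta=\eta$ on $[-\ell/2,\ell/2]$. We may omit the field on column $0$, since it contributes a factor $1+O(M/\ell)$.

Let $A_{\zeta'}$ be the half-box partition function with field $\lambda^+$ and boundary values $\zeta'$ on the three sides. If $\zeta'\ge\zeta$, the four functions theorem [AD] gives
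$$A_{\zeta'}(\tilde\eta^y)\,A_+(\eta)\ge A_{\zeta'}(\tilde\eta)\,A_+(\eta^y).\tag{4.3}$$
Indeed, take two configurations counted on the right. Their maximum and minimum are counted on the left, and the product of their weights is at least as large.

Iterating (4.1) shows that
$$b_0^{|\tilde\eta|}\,\mathsf V(\tilde\eta)=\sum_{\zeta'}A_{\zeta'}(\tilde\eta)\,A^{\rm out}_{\zeta'},$$
where the weight $A^{\rm out}_{\zeta'}$ of the rest of the cylinder is the same for $\tilde\eta$ and $\tilde\eta^y$. By (B2) and monotonicity, the terms with $\zeta'\ge\zeta$ make up all but a negligible fraction of this sum. Summing (4.3) over them gives
$$A_+(\eta^y)\le(1+L^{-1})\,A_+(\eta)\;b_0\,\mathsf V(\tilde\eta^y)/\mathsf V(\tilde\eta).$$

The flip moves one rising step from $y+\frac12$ to $y-\frac12$. Therefore
$$\log\frac{\mathsf V(\tilde\eta^y)}{\mathsf V(\tilde\eta)}=\int_{1<|u-y|<N/2}c_N(u-y)\,d\tilde\eta(u)=H_y+\text{p.v.}\int c_N(u-y)\,dU(u)+O(M/\ell).$$
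For the second equality, integrate by parts outside $[-\ell/2,\ell/2]$, using $\tilde\eta-U=O(M)$ and $\eta-Q=O(M)$. Inside this interval use (B1) and the smoothness of $c_N(u)-1/u$. Now (B3) gives the bound.

*Step 2: a barrier for affine $Q$.* Take $N=4\ell$ and $n/N=\partial_2Q+O(1/N)$. Set
$$U(y)=Q(0)+ny/N+M\chi(y/\ell),\qquad\lambda^+=M\ell^{-2},\qquad b_0=\beta\, e^{C_1M/\ell}.$$
Here $\chi$ is smooth and $4$-periodic, with $\chi\ge-2$, $\chi=-2$ on $[-\frac12,\frac12]$, and $\chi=4$ for $\frac34\le|y|\le\frac54$. Conditions (B1) and (B3) are clear.

By Lemma 4.3, w.o.p. the chain satisfies $w\ge-3M+C_2Mt/\ell$ for $t\le\ell$, where $C_2$ is large if $C_1$ is. This settles the side $t=\ell$.

Now consider the rectangle $[0,c\ell]\times[\frac34\ell,\frac54\ell]$. If $C_2$ is large given $c$, then w.o.p. $w\ge3M$ on its sides $t=0$ and $t=c\ell$, and $w\ge-3M$ on the other two. Apply (F2) centered at $(0,\ell)$, with $q(0,1)=-1$ and $R=\ell^2/(112M)$. For small $c$, after a vertical shift, we get a zero-field Gibbs surface $h'$ that w.o.p. satisfies
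$$|h'-Q-2M+(y-\ell)^2/R|\le M$$
on the rectangle. It lies below the chain on the boundary of the rectangle, and $h'\ge Q+M$ on $y=\ell$. As $\lambda^+\ge0$, monotonicity gives (B2) on the side $y=\ell$. The side $y=-\ell$ is identical. ∎

If $\ell\le\sqrt L$, we may replace $Q$ by its affine part. Thus (a) and Proposition 4.4 hold in that case too.

### 4.3. Loop equations

We show, for general $Q$, that (a) and Proposition 4.4 imply (b) and (c). We work on column $0$. By (a), conditioning outside a smaller box gives w.o.p. an admissible measure. Together with the lattice symmetries, this transfers our conclusions to lines in all three directions, through any point of $B_{\ell/2}$.

For $\pm\operatorname{Im}z>0$, define
$$G(z)=\int_{-\ell}^\ell\frac{dw(u)}{z-u},\qquad Y(z)=\exp\big(G(z)\mp i\pi\varrho(z)\big).$$
Then $Y=Y_0E$, where $Y_0=\exp\int_{-\ell}^\ell\frac{d\eta(u)}{z-u}$ is rational with interlacing zeros and poles. The function $\log E$ is analytic and bounded on $|z|\le\ell/2$, and real on the real axis.

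Let $r_y$ equal $e^{H_y}$ at valleys, $e^{-H_y}$ at peaks, and $0$ elsewhere. The poles of $Y$ are the peaks, with residues $r_y$. The poles of $1/Y$ are the valleys, with residues $-r_y$. On the event in (a),
$$|G(z)|\le CM/|\operatorname{Im}z|\qquad(|z|\le\ell/2).\tag{4.4}$$
All our contours are rectangles whose vertical sides cross the real axis at half-integers near $\pm\ell/4$. There $Y^{\pm1}$ is polynomially bounded and the test functions are negligible, so these sides can be ignored.

**Proof of (b).** Fix $|y_0|\le\ell/8$ and $\epsilon>0$, and put $v_*=\ell/\log^2L$. For $z=y_0+iv$ with $L^\epsilon\le v\le v_*$, let
$$X(z)=Y(z)+Y(z)^{-1}-2\cos\pi\varrho(z),\qquad\phi(u)=\frac{e^{-(u-z)^2/v_*^2}}{z-u}.$$
Integrate $\phi X$ over the contour with horizontal sides $\operatorname{Im}u=\pm2v_*$. By (4.4),
$$X(z)=\sum_{\rm peaks}\phi(y)r_y-\sum_{\rm valleys}\phi(y)r_y+O(M/v_*).\tag{4.5}$$

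We use three further facts.

- Proposition 4.4 gives $\mathbf P(\eta^y)\,r_y(\eta^y)=\mathbf P(\eta)\,r_y(\eta)\,(1+O(M/\ell))$.
- A flip changes $G(z)$ by $O(v^{-2})$, so it changes $X(z)$ by $O((1+|X(z)|)v^{-2})$.
- The residues of $Y_0$ have one sign, as do those of $1/Y_0$. Taking imaginary parts gives $\sum_{|y|\le\ell/4}r_y\,v\,|z-y|^{-2}\le C(1+|X(z)|)$.

The last fact implies
$$\sum_y|\phi(y)|\,r_y\le C\sum_{v'}\big(1+|X(y_0+iv')|\big),$$
where $v'$ ranges over the numbers $2^jv$ in $[v,v_*]$.

Multiply (4.5) by $\bar X|X|^{2p-2}$, take expectations, and pair $\eta$ with $\eta^y$. Put $m=\|X(z)\|_{2p}+1/v$ and $m_*=\sup_v\|X(y_0+iv)\|_{2p}$. The three facts and Hölder's inequality give
$$m^{2p}\le C_p\log L\,\Big[\frac{(1+m_*)^2}{v^2}\,m^{2p-2}+\frac M{v_*}(1+m_*)\,m^{2p-1}\Big].$$
Hence $m\le C_p\log L\,(1+m_*)(1/v+M/v_*)$. This first shows that $m_*\le1$, and then that $X(z)\prec1/v+M/\ell$.

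Since $\operatorname{Im}\log Y_0\in[-\pi,0]$ and $\operatorname{Im}\log E=o(1)$, we can invert the hyperbolic cosine. We get
$$G(z)\prec1/v+M/\ell .$$
For $v\le L^\epsilon$ we use the trivial bound $|G|\le C\log(L/v)$.

Continue $w$ by constants outside $[-\ell,\ell]$. Its harmonic extension to the upper half-plane has gradient of modulus $|G|/\pi$. Integrate this gradient from $y$ up to height $|y-y'|$, across, and down to $y'$. This gives (b) along the column for $|y-y'|\le v_*$. Two general points are joined by two lattice segments, and for distances of order $v_*$ or more, (b) follows from (a). ∎

**Proof of (c).** Call $(h,I)$ an *$i$-pair* if $I$ is a segment of direction $e_i$ and both $h$ and $h+\mathbf 1_I$ are height functions. For $x\in I$, let $I_\pm$ be the parts of $I$ on the two sides of $x$. Define
$$D_i(x)=\sum_{i\text{-pairs},\ I\ni x}\sqrt{\mathbf P(h)\mathbf P(h+\mathbf 1_I)}\;e^{(\lambda(I_+)-\lambda(I_-))/2}.$$
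For $x=(0,y)$, with the appropriate labelling of the sides,
$$D_3(x)=\frac1Z\sum_\eta A_+(\eta^y)A_-(\eta),\qquad D_1(x)=\frac1Z\sum_\eta A_+(\eta)A_-(\eta^y),\tag{4.6}$$
where $\eta$ ranges over the columns with a valley at $y$. These identities are of the same kind as that of [CF].

To prove the first, take a 3-pair with $x\in I$. Keep $h+\mathbf 1_I$ on the right half-box and $h$ on the left. This gives fillings with columns $\eta^y$ and $\eta$. Conversely, take two such fillings and let $m=\eta(y)$. The constraints force the values $m+1$ at $x+e_1$ and $x+e_2$, and $m$ at $x-e_1$ and $x-e_2$. So the right filling can be lowered along the tower with tip $x$, and the left one can be raised along the tower with tip $x$. The union of these towers is $I$. This is a bijection, and it preserves the weights. The second identity follows by exchanging the directions $1$ and $3$.

Write $A_\pm(\eta^y)=A_\pm(\eta)\beta^{\pm1}e^{H_y+\delta_\pm}$, where $\delta_\pm=O(M/\ell)$. The key cancellation is
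$$e^{\delta_+}+e^{\delta_-}=\big(1+e^{\delta_++\delta_-}\big)\big(1+O(M^2/\ell^2)\big).$$
Multiply it by $\mathbf P(\eta)e^{H_y}$ and sum over $\eta$. Up to a negligible error,
$$\beta^{-1}D_3(0,y)+\beta D_1(0,y)=\big(1+O(M^2/\ell^2)\big)\,\mathbf E\,r_y .\tag{4.7}$$

Let $\phi$ be analytic and $O(e^{-c(\operatorname{Re}z)^2/s^2})$ on and inside the contour with horizontal sides $\operatorname{Im}z=\pm s$. On these sides
$$Y-Y^{-1}=\mp2i\sin\pi\varrho+2G\cos\pi\varrho+O(M^2/s^2).$$
The residue theorem gives
$$\sum_y\phi(y)\,r_y=\frac2\pi\int\phi\sin\pi\varrho\;du+2\int\phi\cos\pi\varrho\;dw+O(M^2/s).\tag{4.8}$$

Let $\mu_3=\mu$, and obtain $\mu_1,\mu_2$ by permuting the indices. Evaluate them at $\rho=\nabla Q(x)$. Then $2\pi\mu_3=\beta\sin\pi\rho_2$ and $2\pi\mu_1=\beta^{-1}\sin\pi\rho_2$. Apply (4.7) and (4.8) on each column, with $\phi$ proportional to $g\mu/\sin\pi\rho_2$. Integrate by parts and sum over the columns. This gives the case $l=2$ of
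$$\sum_xg\mu\Big(\frac{D_i}{\mu_i}+\frac{D_j}{\mu_j}\Big)=4\int g\mu-4\pi\,\mathbf E\big\langle\partial_l(g\mu\cot\pi\rho_l),w\big\rangle+O(M^2/s^2),\tag{4.9}$$
where $\{i,j,l\}=\{1,2,3\}$. The other two cases follow by symmetry.

Next let $\phi=g\mu/\mu_i$, and expand around the midpoint $c_I$ of each segment. The first-order terms cancel in the sum over $x\in I$. Moreover $k=O(M)$ w.o.p., and $\lambda^2+|\lambda|/s+\operatorname{osc}\lambda\le CMs^{-2}$. Hence
$$\sum_x\phi D_i=\sum_{i\text{-pairs}}\sqrt{\mathbf P(h)\mathbf P(h+\mathbf 1_I)}\;k\,\phi(c_I)+O(M^Cs^{-2}).$$
In particular, the labelling of the sides does not matter in (4.9). By (3.1), the same expansion gives
$$2\,\mathbf EJ(g)=\sum_xgD_3+O(M^Cs^{-2}).$$

Add (4.9) for $l=1$ and $l=2$, and subtract it for $l=3$. The left side becomes $2\sum gD_3$. Since
$$\mu'=\pi\mu\,(\cot\pi\rho_1+\cot\pi\rho_3,\ \cot\pi\rho_2+\cot\pi\rho_3),$$
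the result is (c). ∎

### 4.4. Beyond the scale $\sqrt L$

To make the error in (c) smaller than $1/L$, we need $\ell\gg\sqrt L$. At that scale the curvature of $Q$ matters, so we need curved barriers.

For $\rho\in\mathcal A$, define $\tau$ by $\sigma_{11}\tau+\sigma_{12}=i\pi$. Then $\Delta_\rho F(y+\tau t)=0$ for every holomorphic $F$.

**Lemma 4.5.** There is an absolute $\varepsilon_0>0$ with the following property. Let $\sqrt L\le N\le L$, let $\rho\in\mathcal A$ with $n=N\rho_2$ an integer, and let $\lambda$ be a constant with $|\lambda|\le N^{\varepsilon_0-2}$. Let
$$F(z)=c_0+c_1e^{2\pi iz/N}+c_2e^{4\pi iz/N},\qquad|c_1|,|c_2|\le N^{\varepsilon_0},$$
$$U(t,y)=\rho\cdot x-\frac{\lambda t^2}{2\sigma_{11}}+\operatorname{Re}F(y+\tau t).$$
Then the chain with $b_t=\beta(\rho)e^{-\lambda t}$, started from $\lfloor U(0,\cdot)\rfloor$, satisfies $h-U\prec1$ for $0\le t\le N$.

*Proof.* We may take $c_0=0$. We create the profile by applying a field in the region $t<0$. Let $u=\chi(t/N)\operatorname{Re}F(y+\tau t)$, where $\chi$ is smooth, vanishes on $(-\infty,-1]$ and equals $1$ on $[0,\infty)$.

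Fix $x,x'$ in the same column $t\in[0,N]$. Put $r=N^{1-\varepsilon_0}$ and $f=g_r(\cdot-x)-g_r(\cdot-x')$, periodized in $y$. For $|\theta|\le1$, let $\nu_\theta$ be the measure (4.2) with $t_1=-t_0=2N\log^2L$, first column $\lfloor\rho\cdot x\rfloor$, $b=b_{t_1}$, and field
$$\lambda_\theta=\lambda-\Delta_\rho u+\theta f .$$
Under $\nu_0$, the columns $t\ge0$ form the chain of the statement, with a random initial column.

Put $w=h-\rho\cdot x$. Comparing with constant fields and using Lemma 4.3, we get $w\prec N^{2\varepsilon_0}$ under $\nu_\theta$, and $w\prec N^{\varepsilon_0}$ under $\nu_0$. So the affine case of Theorem 4.2 applies in boxes of radius $N/4$.

Let $\phi$ solve $\Delta_\rho\phi=f$ on the cylinder, with mean zero on each column. It is $O(\log N)$, is smooth on scale $r$, and decays exponentially in $|t|/N$. We may cut it off at $|t|=N\log^2L$. We compute $\nu_\theta(\mathcal L\langle\phi,h\rangle)$ in two ways.

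First, $\phi$ is a convolution with $g_{r/2}$. So Lemma 3.1, part (c) with $s=r/2$, and (2.1) give
$$\nu_\theta(\mathcal L\langle\phi,h\rangle)=\mu(\rho)\,\nu_\theta\langle f,w\rangle+O(N^{C\varepsilon_0-1}).$$

Second, pair each move with its reverse and use $\nu_\theta(h+\mathbf 1_I)=e^{\lambda_\theta(I)}\nu_\theta(h)$. This gives
$$\nu_\theta(\mathcal L\langle\phi,h\rangle)=-\nu_\theta J(\lambda_\theta\phi)+O(N^{C\varepsilon_0-1})=-\mu(\rho)\int\lambda_\theta\phi+O(N^{C\varepsilon_0-1/2}).$$
In the last step we convolved $\lambda_\theta\phi$ with $g_{\sqrt N}$ and used (c).

Now $\int\lambda_\theta\phi=-\int fu+O(\log N)$. For small $\varepsilon_0$ we conclude that $\nu_\theta\langle f,w-u\rangle=O(\log N)$. This quantity is the derivative in $\theta$ of $\log\nu_0\big(e^{\theta\langle f,w-u\rangle}\big)$. Hence $\langle f,w-u\rangle\prec1$ under $\nu_0$.

By (b), it follows that $(w-u)(x)-(w-u)(x')\prec1$. The column averages are given by Lemma 4.3, where $\vartheta_t=\rho_1-\lambda t/\sigma_{11}+O(\lambda^2t^2)$. So under $\nu_0$, the function $h-U$ is constant up to $\prec1$ for $0\le t\le N$. Monotonicity in the initial column and invariance under vertical shifts finish the proof. ∎

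**End of the proof of Theorem 4.2.** Let $\sqrt L\le\ell\le L^{1/2+\gamma}$. By Section 4.3, it suffices to prove (a) and to construct a barrier.

Take $N=\ell L^{2\gamma}$, and $\rho=\nabla Q(0)+O(1/N)$ with $N\rho_2$ an integer. Let
$$Q^+(x)=Q(x)+M\,P(x/\ell),\qquad P(t,y)=8\big(y^2-\tfrac12+t\big)+C_1t(1-t).$$
Choose $C_1$ so large that $\lambda^+:=-\Delta_\rho Q^+\ge\sup\lambda$. We have $P\ge4$ on the three outer sides of $[0,1]\times[-1,1]$, and $P\le-2$ on $\{0\}\times[-\frac12,\frac12]$.

The polynomial $Q^+-\rho\cdot x+\lambda^+t^2/(2\sigma_{11})$ is annihilated by $\Delta_\rho$. It is therefore the real part of a quadratic polynomial in $y+\tau t$. Choose $F$ as in Lemma 4.5, with this quadratic as its second-order Taylor polynomial at $0$. Then $|c_1|,|c_2|\le CL^{6\gamma}$, so the lemma applies with the field $\lambda^+$ if $\gamma$ is small.

The resulting $U$ satisfies $|D^j(U-Q^+)|\le C\ell^{-j}$ on the box, for $j\le2$. This gives (B1) and (B2) for $U(0,\cdot)$. For (B3), the choice of $\tau$ gives, at $t=0$,
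$$\text{p.v.}\int c_N(u-y)\,dU(0,u)=-\pi\operatorname{Im}F'(y)=\sigma_{11}(\partial_1U-\rho_1)+\sigma_{12}(\partial_2U-\rho_2).$$
Since $\log\beta=\partial_{\rho_1}\sigma$, the right side equals $\log\beta(y)-\log\beta(\rho)+O(M/\ell)$.

Finally, the same construction with $P=\pm C_1(2-t^2)$, started at $t=-\ell$, gives (a) by monotonicity. ∎

## 5. Local equilibrium

We return to the torus. Let
$$w=h-\Psi_t,\qquad\mathcal F_t=\{h:\max|w|\le3K\},\qquad\lambda_t=-\Delta_{\nabla\Psi_t}\Psi_t .$$
Thus $\partial_t\Psi=-\mu(\nabla\Psi)\lambda$. Let $\bar w=\sum_xw(x)\,g_\kappa(\cdot-x)$ and $\square=[-\frac12,\frac12]^2$. The error in the current is the vector field
$$R=\Big[g_\kappa*\big(J-\mu(\nabla\Psi)\big)-\mu'(\nabla\Psi)\cdot\nabla\bar w\Big](1,1)-\tfrac12\,\partial_2\big(\mathbf 1_\square*\bar w-\bar w\big)\,(1,0).$$
On $\mathcal F_t$ we have $|R|\le CK$. From now on $\mathcal G$ denotes the linearization around $\Psi$, in microscopic units. Lemma 3.1 and (2.1) give
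$$(\partial_t+\mathcal L)\bar w=\mathcal G\bar w+\operatorname{div}R+O(L^{-3}).\tag{5.1}$$

For a probability measure $\nu$, define the entropy production relative to the field $\lambda_t$ by
$$\mathcal I_t(\nu)=\sum_{3\text{-pairs}}\frac1{2k}\Big(e^{\lambda_t(I)/4}\sqrt{\nu(h)}-e^{-\lambda_t(I)/4}\sqrt{\nu(h+\mathbf 1_I)}\Big)^2,\qquad\bar{\mathcal I}_t=\mathcal I_t+L^{-1/2}.$$

Consider the scales $s_j=\kappa^j\le L$, $j\ge1$. Their number is bounded. Let $\Gamma_{i,j}$ be the Gaussian kernel of variance $s_j^2-s_i^2$, and put $R_j=\Gamma_{1,j}*R$.

**Proposition 5.1.** Let $\nu$ be supported on $\mathcal F_t$. For every $j$,
$$\nu\int\big(|R_j|-\kappa^6/s_j\big)_+^2\le K^C\,\bar{\mathcal I}_t(\nu).\tag{5.2}$$
If $\phi=\varphi(\cdot/L)$, with $\varphi$ a vector field bounded in $C^4$, then
$$\Big|\nu\int\phi\cdot R\Big|\le CL^{1-\gamma}+K^CL\,\bar{\mathcal I}_t(\nu)^{1/2}.\tag{5.3}$$

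### 5.1. Distance from the Gibbs measures

For a box $B$, let $\mathbf E_B$ be the expectation under the Gibbs measure in $B$ with field $\lambda_t$, given the configuration $\zeta$ outside $B$. Let
$$\mathcal D(B)=\sum_\zeta\nu(\zeta)\sum_h\Big(\sqrt{\nu(h|\zeta)}-\sqrt{\pi_B^{\zeta,\lambda_t}(h)}\Big)^2 .$$
Write $B(x,\ell)=\lfloor x\rfloor+B_\ell$. We claim that, for $\ell\le L^{1/2+\gamma}$,
$$\int\mathcal D(B(x,\ell))\,dx\le C\ell^4\,\bar{\mathcal I}_t(\nu).\tag{5.4}$$

If the field were constant in each box, this would be Lemma 3.2 applied to the square root of the conditional density. In fact the field oscillates by $O(\ell/L^2)$ in a box. Freezing it changes the Gibbs measure by at most $K^C\ell^3/L^2$ in Hellinger distance. This follows from Theorem 4.2(a), or trivially if $\ell\le K^{10}$. Freezing it also costs $K^C\ell^2L^{-4}$ per site in $\mathcal I_t$. Each error contributes at most $K^C\ell^6L^{-2}\le\ell^4L^{-1/2}$ to the left side, which proves (5.4).

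For an event $A$, and a function $G$ with $|G|\le1$ and $\mathbf E_BG=0$,
$$\nu(A)\le2\,\nu(\mathbf E_B\mathbf 1_A)+2\,\mathcal D(B),\qquad|\nu(G)|\le2\,\mathcal D(B)^{1/2}.\tag{5.5}$$

**Lemma 5.2.** Let $B_1,\dots,B_m$ be boxes with disjoint closures. Let $G_b$ depend on the closure of $B_b$, with $|G_b|\le1$ and $\mathbf E_{B_b}G_b=0$. Then $S=\sum_bG_b$ satisfies, up to a negligible error,
$$\nu\big(|S|-\sqrt m\log L\big)_+^2\le Cm\sum_b\mathcal D(B_b).$$

*Proof.* Condition outside all the boxes. The Gibbs measure is then a product, and we work in its $L^2$ space. Write $\mathbf E_b=\mathbf E_{B_b}$. Write the square root of the conditional density as $c+u$, where $c\in[0,1]$ and $u$ is centered. By Hoeffding's inequality, the contribution of $c$ is negligible.

Put $\mathcal E=\sum_b\|(1-\mathbf E_b)u\|^2$. Its average over the conditioning is at most $\sum_b\mathcal D(B_b)$, so it suffices to prove $\|Su\|^2\le Cm\mathcal E$. Clearly
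$$\Big\|\sum_bG_b(1-\mathbf E_b)u\Big\|^2\le m\mathcal E .$$
In $\|\sum_bG_b\mathbf E_bu\|^2$, the diagonal terms add up to at most $m\|u\|^2\le m\mathcal E$, by the Efron–Stein inequality. The term with $b\ne b'$ equals the scalar product of $\mathbf E_b(G_bu)$ and $\mathbf E_{b'}(G_{b'}u)$. As $\|\mathbf E_b(G_bu)\|\le\|(1-\mathbf E_b)u\|$, these terms also add up to at most $m\mathcal E$. ∎

### 5.2. Proof of Proposition 5.1

Let $i_*$ be the largest $i$ with $s_{i+1}\le L^{1/2+\gamma}$. For $i\le i_*$, set
$$B_i(x)=B(x,s_{i+1}),\qquad M_i=\min(s_i^\theta,6K),$$
where $\theta>0$ is a small absolute constant. Let $\chi_i(x)$ be the indicator that $w$ oscillates by at most $M_i$ on $\partial B_i(x)$.

On this event the Gibbs measure in $B_i(x)$ is admissible, with $Q$ the second-order Taylor polynomial of $\Psi_t$ plus a constant. Theorem 4.2(c) gives
$$\chi_i(x)\,\big|\mathbf E_{B_i(x)}R_i(x)\big|\le M_i^C\,s_i^{-2}.\tag{5.6}$$
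Indeed, $R_i$ differs from the expression in (c) in three ways, each controlled by (a) and integration by parts:

- The term containing $\mathbf 1_\square$ is $O(M_is_i^{-3})$.
- Commuting $g_\kappa$ with $\mu'(\nabla\Psi)$ costs $O(M_i\kappa/(Ls_i))$.
- Replacing $\Psi$ by $Q$ costs $O(s_{i+1}^4L^{-4}+M_is_{i+1}^2L^{-2}s_i^{-1})$.

We choose $\theta$ so that $M_i^C\le s_i$ in (5.6).

Call $x$ *rough* if, for some $i$, $w$ oscillates by more than $M_i$ on the closure of $B_i(x)$. On $\mathcal F_t$ this can only happen for boxes of radius at most $K^C$. By Theorem 4.2(b), it has negligible probability under the Gibbs measure in a box $K$ times larger. Hence (5.4) and (5.5) give
$$\int\nu(x\text{ is rough})\,dx\le K^C\,\bar{\mathcal I}_t .\tag{5.7}$$

Let $V_1(x)$ be $R(x)$ times the indicator that $w$ oscillates by at most $\kappa$ on the closure of $B_1(x)$. Define recursively
$$U_i(x)=\chi_i(x)\,\mathbf E_{B_i(x)}V_i(x),\qquad G_i=\chi_iV_i-U_i,\qquad V_{i+1}=\Gamma_{i,i+1}*U_i .$$
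With the Gaussians cut off, $G_i(x)$ depends only on the closure of $B_i(x)$, and $\mathbf E_{B_i(x)}G_i(x)=0$.

We claim that $U_i(x)=\chi_i(x)\,\mathbf E_{B_i(x)}R_i(x)$ up to a negligible error. For $i=1$ this follows from (a). For the induction step, suppose that $\chi_{i+1}(x)=1$. Since $M_i\ge\max(\kappa^\theta,\kappa^{-\theta}M_{i+1})$, part (b) shows that, w.o.p. under $\mathbf E_{B_{i+1}(x)}$, all the $\chi_i$ entering $V_{i+1}(x)$ equal one. The claim follows from the tower property.

By (5.6), therefore,
$$|U_i|+|G_i|\le\kappa^3\min\big(s_i^{-1},K^Cs_i^{-2}\big),\qquad|U_{i_*}|\le L^{-1-\gamma}.\tag{5.8}$$
With $j'=\min(j,i_*)$, and up to a negligible error,
$$R_j=\sum_{i\le j'}\Gamma_{i,j}*(G_i+Z_i)+\Gamma_{j',j}*U_{j'} ,\tag{5.9}$$
where $|Z_i(x)|\le K^C\mathbf 1_{x\text{ rough}}$. By (5.7), $\nu\int|Z_i|^2\le K^C\bar{\mathcal I}_t$.

*Proof of (5.2).* By (5.8), the last term of (5.9) is at most $\kappa^3/s_j$. The same holds for $G_j$, when it is present.

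For $i<j$, write $\Gamma_{i,j}*G_i(x)$ as an average, over translations, of Riemann sums on a grid of spacing about $3s_{i+1}$. Each sum has $m=O((s_j\log L/s_{i+1})^2)$ terms. They belong to boxes with disjoint closures and are bounded by $A=C\|G_i\|_\infty s_{i+1}^2/s_j^2$. By (5.8), $A\sqrt m\log L\le\kappa^5/s_j$.

Apply Lemma 5.2 to each component, average over the translations, and integrate over $x$. Using (5.4) and (5.8),
$$\nu\int\big(|\Gamma_{i,j}*G_i|-2\kappa^5/s_j\big)_+^2\le CA^2m^2s_{i+1}^4\,\bar{\mathcal I}_t\le K^C\,\bar{\mathcal I}_t .$$
Summing over $i$ gives (5.2).

*Proof of (5.3).* Put $\tilde\phi=2\phi-\Gamma_{1,i_*}*\phi$. Then $\phi=\Gamma_{1,i_*}*\tilde\phi+O(L^{-2+4\gamma})$, so it suffices to bound $\nu\int\tilde\phi\cdot R_{i_*}$. By (5.4), (5.5) and Cauchy–Schwarz,
$$\int|\nu(G_i(x))|\,dx\le C\|G_i\|_\infty\,s_{i+1}^2\,L\,\bar{\mathcal I}_t^{1/2}\le K^CL\,\bar{\mathcal I}_t^{1/2}.$$
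The $Z_i$ satisfy the same bound, and $U_{i_*}$ contributes $O(L^{1-\gamma})$. ∎

## 6. The confined dynamics

Let $\alpha=L^{-1/10}$. Let $t_0\le L^{1/5}$ be a deterministic time, to be chosen in Lemma 6.2. A move of length $k\le\kappa$ with tip $x$ is *active* if it is downward and $w(x)>K$, or if it is upward and $w(x)<-K$.

The *confined dynamics*, with law $\hat{\mathbb P}$, is the original one except that after time $t_0$ each active move has an additional rate $\alpha$. Let $\mathcal N$ be the number of these forced jumps up to time $TL^2$.

### 6.1. Confinement

**Lemma 6.1.** Under $\hat{\mathbb P}$, w.o.p. $h_t\in\mathcal F_t$ for all $t\le TL^2$.

*Proof.* We treat the upper bound on $w$; the lower bound is symmetric. Consider a window of radius $L^{2/5}$ around a site $x_0$, during a time at most $L^{1/5}$. There $\Psi$ is within $1$ of a time-independent affine function, of some slope $\rho$.

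*A comparison process.* On a very large auxiliary torus, run the dynamics $\tilde h$ in which every downward move has an additional rate $\alpha'\in\{0,\alpha\}$. The added part is the growth process of [BF, T]. The uniform measure is stationary, because upward and downward moves are equally numerous. Start from it, with slope close to $\rho$.

By (F1) and stationarity, the oscillation of $\tilde h-\rho\cdot x$ in the window is $\prec1$, simultaneously at all the times considered. So all towers there have length $\prec1$.

Every site is also within distance $\prec1$ of a downward move. Indeed, if $x$ cannot be lowered by itself, then $\tilde h-\rho\cdot x$ is larger by $\rho_i$ at some neighbour $x-e_i$. This can be repeated only $\prec1$ times.

Apply Lemma 3.1 to a smooth average of $\tilde h$ over the window. The symmetric part of the drift is $\prec L^{-2/5}$, and the martingale is $\prec L^{-3/10}$. The additional moves give a downward drift between $\alpha'L^{-\epsilon}$ and $\alpha'L^{\epsilon}$, w.o.p. for every $\epsilon>0$. Writing $\tilde w=\tilde h-\Psi$, we obtain w.o.p.:

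- If $\alpha'=0$ and $\tilde w$ starts just above $\kappa$, then it stays below $2\kappa$.
- If $\alpha'=\alpha$ and $\tilde w$ starts just above $2K$, then it stays in $(K+1,3K-1)$ during a time $t_*=\sqrt K/\alpha$, and it ends below $2K$.

*Coupling.* Use the same clocks for $h$ and $\tilde h$ in the window. Forced jumps also preserve the order $h\le\tilde h$. To see this, suppose that $h(x)=\tilde h(x)$ and that $\tilde h$ moves down with tip $x$. Then $h$ has this move, its tower is no longer, and $w(x)>K$, so the move is active. An upward forced jump of $h$ only affects sites where $w<-K+\kappa$.

Until $h$ leaves $\mathcal F_t$, each update involves only sites within distance $CK$ of its tip. A violation of the order at $x_0$ therefore requires a chain of $L^{2/5}/(CK)$ successive rings, each within distance $CK$ of the previous one. In time $L^{1/5}$ this has negligible probability.

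Use the first comparison on $[0,t_0]$, and the second on the successive intervals of length $t_*$ after $t_0$. Each of these intervals ends with $|w|\le2K$. A union bound over sites and intervals concludes the proof. ∎

### 6.2. Entropy bounds

Let $\Sigma_t=\int\sigma(\nabla\Psi_t)$ and $\delta=1/200$. We write $\operatorname{Ent}$ for Shannon entropy.

**Lemma 6.2.** We have $\log|\mathcal F_t|\le-\Sigma_t+L^{2-\delta}$. Moreover, there is $t_0\le L^{1/5}$ such that the original dynamics satisfies $\operatorname{Ent}(h_{t_0})\ge-\Sigma_{t_0}-L^{2-\delta}$.

*Proof.* Let $\ell=L^{1/100}$. If $\zeta$ is within $CK$ of a plane of slope $\rho$, then the number $Z(\zeta)$ of its extensions to $B_\ell$ satisfies
$$\log Z(\zeta)=-|B_\ell|\,\sigma(\rho)+O(K\ell).\tag{6.1}$$

To prove this, take two such boundary conditions $\zeta,\zeta'$ near the same plane. By Theorem 4.2(a), most extensions of $\zeta$ stay within $CK$ of the plane. Truncating one of these between the minimal and maximal extensions of $\zeta'$ changes it only within distance $CK$ of the boundary. Thus $\log Z(\zeta)-\log Z(\zeta')=O(K\ell)$. Under $\pi_\rho$, the Gibbs property and subadditivity of entropy show that the mean of $\log Z(\zeta)$ is $-|B_\ell|\sigma(\rho)+O(\ell)$. Now (F1) gives (6.1).

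Cover the torus, except for $O(L^2/\ell)$ sites, by non-adjacent boxes of radius $\ell$. The first claim follows from (6.1).

The entropy of $h_t$ lies between $0$ and $CL^2$ for $t\le L^{1/5}$. Its derivative dominates the entropy production with zero field. So at some time $t_0\le L^{1/5}$ this production is at most $CL^{9/5}$.

By Lemma 3.2 and Cauchy–Schwarz, the mean total variation distances between the conditional laws in the boxes and the uniform laws add up to $O(L^{19/10})$. In each box, the conditional entropy differs from $\log Z(\zeta)$ by at most $C\ell^2$ times this distance, plus one. Finally, $\operatorname{Ent}(h_{t_0})$ is at least the sum of the conditional entropies. Lemma 6.1 and (6.1) give the second claim. ∎

Let $\mathcal C$ be the event that $h_t\in\mathcal F_t$ for all $t\in[t_0,TL^2]$.

**Proposition 6.3.** Let $\Phi_t(h)$ be polynomially bounded in $L$. Suppose that $\nu(\Phi_t)\le\frac12\bar{\mathcal I}_t(\nu)$ for every $t$ and every $\nu$ supported on $\mathcal F_t$. Then
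$$\hat{\mathbb E}\Big[\mathbf 1_{\mathcal C}\Big(\int_{t_0}^{TL^2}\Phi_t(h_t)\,dt\Big)_+\Big]\le CL^{2-\delta}+C\kappa\alpha\,\hat{\mathbb E}\mathcal N .$$

*Proof.* Let $m_t(h)=\exp(\langle\lambda_t,w\rangle+\Sigma_t)$. By Lemma 6.2, $m_t(\mathcal F_t)\le\exp(2L^{2-\delta})$. Since $\partial_t\Sigma=\int\lambda\,\partial_t\Psi$, we have $\partial_t\log m_t=O(K/L)$ on $\mathcal F_t$.

Let $\mathbb P_m$ be the original dynamics started at time $t_0$ from the unnormalized measure $m_{t_0}$. Let $u_t$ be its distribution at time $t$, weighted by $\exp\int_{t_0}^t\Phi$ and killed on leaving $\mathcal F$. Then $\partial_tu=\mathcal Lu+\Phi u$ on $\mathcal F_t$, and the killing only decreases $u$. To justify the differentiation below, one may first replace the killing by a large negative potential.

Let $\mathcal Z_t=\sum_hu_t^2/m_t$ and $\nu=u_t^2/(m_t\mathcal Z_t)$. Write $\nu'=\nu(h+\mathbf 1_I)$. By the symmetry of $\mathcal L$,
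$$\frac1{\mathcal Z}\sum_h\frac um\,\mathcal Lu=-\sum_{3\text{-pairs}}\frac1{2k}\Big(\nu+\nu'-2\cosh\big(\tfrac12\lambda(I)\big)\sqrt{\nu\nu'}\Big).$$
Expand in $\lambda(I)=O(K/L)$ and use $2\sqrt{\nu\nu'}\le\nu+\nu'$. The right side is at most
$$-\mathcal I_t(\nu)+\tfrac12\,\nu\big[\mathcal L\langle\lambda,h\rangle+J(\lambda^2)\big]+K^C/L .$$

For a smooth scalar function $\phi=\varphi(\cdot/L)$, the definition of $R$ gives, on $\mathcal F_t$,
$$J(\phi)=\int\phi\,\mu(\nabla\Psi)+\int\phi\,R\cdot e_2+O(K^CL).\tag{6.2}$$
Apply (6.2) and (5.3) to $L^2\partial_3\lambda$ and $L^2\lambda^2$. With Lemma 3.1, we get
$$\nu\big[\mathcal L\langle\lambda,h\rangle+J(\lambda^2)\big]=\int\big(\lambda\,\partial_t\Psi+\mu\lambda^2\big)+O\big(K^CL^{-1}(1+\mathcal I_t^{1/2})\big).$$
The integral vanishes by the hydrodynamic equation. Consequently
$$\partial_t\log\mathcal Z_t\le2\nu(\Phi_t)-\mathcal I_t(\nu)+K^C/L\le2L^{-1/2}.$$
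Cauchy–Schwarz now yields
$$\mathbb E_m\big[\mathbf 1_{\mathcal C}\,e^{\int\Phi}\big]\le\exp(CL^{2-\delta}).$$
Adding the case $\Phi=0$ gives the same bound with $(\int\Phi)_+$ in the exponent.

Raising a rate from $1/(2k)$ to $1/(2k)+\alpha$ costs at most $2k\alpha^2$ in relative entropy per unit time. With Lemma 6.2, this gives
$$\hat{\mathbb E}\log\frac{d\hat{\mathbb P}}{d\mathbb P_m}\le2L^{2-\delta}+2\kappa\alpha\,\hat{\mathbb E}\mathcal N .$$
The logarithm has a polynomially bounded second moment. So, by Lemma 6.1, conditioning on $\mathcal C$ changes this bound negligibly. The entropy inequality for $\hat{\mathbb P}(\cdot\,|\,\mathcal C)$ finishes the proof. ∎

## 7. Conclusion of the proof of Theorem 2.2

### 7.1. Forced jumps are rare

**Proposition 7.1.** $\hat{\mathbb E}\mathcal N\le K^CL^{2-\delta}$.

*Proof.* By (5.1), for $t\ge t_0$ the confined dynamics satisfies
$$d\bar w=\big(\mathcal G\bar w+\operatorname{div}R+\mathsf P+O(L^{-3})\big)dt+d\mathcal M,\qquad\mathsf P=\alpha\sum_{\rm active}\pm\,g_\kappa*\mathbf 1_I ,\tag{7.1}$$
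where $\mathcal M$ is a martingale.

Truncate each $R_j$ to write $R_j=R_j'+R_j''$, with
$$|R'_j|\le\kappa^6/s_j,\qquad|R_j''|=\big(|R_j|-\kappa^6/s_j\big)_+ .$$
Let $j_*$ be the last index. Inserting this splitting into the identity
$$R=\sum_{j<j_*}\big(R_j-\Gamma_{j,j+1}*R_j\big)+R_{j_*}$$
gives a decomposition $R=R'+R''$. Let $z$ solve (7.1) with $R'$ in place of $R$, without $\mathsf P$, and with $z_{t_0}=\bar w_{t_0}$.

We claim that w.o.p. $|z_t(x)|\le K^{2/3}$, for each $(t,x)$. The fundamental solution $p(s,y;t,x)$ of $\partial_t-\mathcal G$ is a probability density in $y$. After rescaling, the classical estimates for smooth coefficients [F, Chapter 9] give
$$p\le\frac C{t-s},\qquad\int|D_y^np|\,dy\le C(t-s)^{-n/2}\quad(n\le3).$$

In Duhamel's formula, the initial condition contributes $O(\kappa)$, by the proof of Lemma 6.1. The term $R'_j$ with $j<j_*$ contributes at most
$$C\,\frac{\kappa^6}{s_j}\int_0^\infty\min\big(r^{-1/2},\,s_{j+1}^2r^{-3/2}\big)\,dr\le C\kappa^7 .$$
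The last term contributes at most $C\kappa^6L/s_{j_*}\le C\kappa^7$.

It remains to bound the stochastic integral, which we stop on leaving $\mathcal F$. Its jumps are bounded. Each site lies in at most $CK$ towers, so its bracket is at most
$$CK\int\frac{ds}{1+t-s}\le CK\log L .$$
By Bernstein's inequality for martingales, it is $\prec\sqrt K$. This proves the claim.

The difference $v=\bar w-z$ solves $\partial_tv=\mathcal Gv+\operatorname{div}R''+\mathsf P$ with $v_{t_0}=0$. By ellipticity,
$$\tfrac12\,\partial_t\|v\|_2^2\le C\|R''\|_2^2+\int v\,\mathsf P .$$
On the tower of an active downward move, $g_\kappa*\bar w\ge K-C\kappa$, because $w$ is Lipschitz and $k\le\kappa$. Hence w.o.p. $g_\kappa*v\ge1$ there. Upward moves are symmetric. So at each time, w.o.p.,
$$\int v\,\mathsf P\le-\alpha\,\#\{\text{active moves}\}.$$

Integrate over time and take expectations. The exceptional events contribute negligibly, since all second moments are polynomially bounded. Using (5.2) and Proposition 6.3, we obtain
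$$\hat{\mathbb E}\mathcal N\le1+C\,\hat{\mathbb E}\Big[\mathbf 1_{\mathcal C}\int\|R''\|_2^2\,dt\Big]\le K^C\big(L^{2-\delta}+\alpha\,\hat{\mathbb E}\mathcal N\big).$$
Since $\hat{\mathbb E}\mathcal N$ is finite and $K^C\alpha\to0$, the last term can be absorbed. ∎

Couple the original process $h$ and the confined process $\hat h$ as in Section 3.1. A forced jump changes $\|h-\hat h\|_1$ by at most $\kappa$. By (3.2),
$$\sup_{t\le TL^2}\mathbb E\|h_t-\hat h_t\|_1\le\kappa\,\hat{\mathbb E}\mathcal N=o(L^2).\tag{7.2}$$
Together with Lemma 6.1, this proves part (i) of Theorem 2.2. It also shows that it suffices to prove part (ii) for the confined dynamics.

### 7.2. The Boltzmann–Gibbs principle

Let $\varphi$ be a smooth space-time vector field, with derivatives bounded uniformly in $L$. Put
$$X_t=L^{-3}\int\varphi(t/L^2,x/L)\cdot R(x)\,dx .$$
By (5.3), for $\theta>0$ and $\nu$ supported on $\mathcal F_t$,
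$$\pm\theta\,\nu(X_t)\le\tfrac12\bar{\mathcal I}_t(\nu)+C\theta L^{-2-\gamma}+K^C\theta^2L^{-4}.$$
Apply Propositions 6.3 and 7.1 with both signs and $\theta=L^{2-\delta/2}$. For every $t\le T$,
$$\hat{\mathbb E}\Big[\mathbf 1_{\mathcal C}\Big|\int_{t_0}^{tL^2}X_s\,ds\Big|\Big]\le CL^{-\gamma}+K^CL^{-\delta/2}\longrightarrow0 .\tag{7.3}$$

### 7.3. The martingale

For each $i$ with $t_i>0$, test (7.1) against
$$\phi^i_s(x)=L^{-2}\,\big(S^L_{s/L^2,\,t_i}\varphi_i\big)(x/L),\qquad t_0\le s\le t_iL^2 .$$
The term $\mathcal G\bar w$ cancels the time derivative of $\phi^i$. The term $\operatorname{div}R$ tends to zero by (7.3). The term $\mathsf P$ has expected absolute value at most $C\kappa L^{-2}\hat{\mathbb E}\mathcal N$, which tends to zero.

Replacing $\bar w$ by $w$ at the endpoints costs $O(K^CL^{-2})$. By Lemmas 3.1 and 6.1, the interval $[0,t_0]$ contributes $O(K^Ct_0/L)$ in probability. Therefore
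$$\xi^L_{t_i}(\varphi_i)-\xi^L_0(S^L_{0,t_i}\varphi_i)=\int_{t_0}^{t_iL^2}\!\!\int\phi^i_s\,d\mathcal M_s+o(1)$$
in probability.

W.o.p. these martingales have jumps of size $O(KL^{-2})$. Forced jumps contribute $O(K^C\alpha)$ to their brackets. Since each move has $J$-mass $k/4$, the other jumps contribute
$$\int\sum_{\rm moves}\frac1{2k}\,(g_\kappa*\phi^i_s)(I)\,(g_\kappa*\phi^j_s)(I)\,ds=2\int J(\phi^i_s\phi^j_s)\,ds+o(1).$$
By (6.2) and (7.3), this converges in probability to
$$2\int_0^{t_i\wedge t_j}\!\!\int\mu(\bar\rho+\nabla\psi_s)\,S_{s,t_i}\varphi_i\;S_{s,t_j}\varphi_j\;du\,ds .$$
The martingale central limit theorem gives part (ii). ∎
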